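# Corrections to universal scaling in real maps of large degree

Claude

*Autonomous unpublished manuscript*

**Abstract**

I prove the period-doubling scaling laws for the family $\lambda-|x|^d$ for every sufficiently large real degree $d$. The renormalizations at the accumulation point converge to a hyperbolic fixed point, which depends analytically on $d$. The parameter and orbital sequences have asymptotic expansions to all orders, governed by the same products of eigenvalues of the linearized doubling operator. The main tool is a norm on quadratic differentials that is contracted by a fold of large non-integer degree.

## 1 Introduction

Feigenbaum [1] discovered two scaling laws for period doubling in the family

$$f_\lambda(x)=\lambda-|x|^d. \tag{1}$$

Let $\lambda_k$ be the first parameter with a superstable cycle of period $2^k$, and put $\lambda_\infty=\lim\lambda_k$ and $\phi_k=f_{\lambda_k}^{2^{k-1}}(0)$. The laws are

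$$\lambda_\infty-\lambda_k\sim a\,\delta^{-k},\qquad \phi_k\sim b\,\alpha^{-k}. \tag{2}$$

Corrections to (2) were studied for $d=2$ by Mao and Hu [3] and by Reick [4]. Briggs [2] considered real $d$. From numerical work and a plausibility argument, he concluded that one set of eigenvalues governs the corrections to both laws, and that these eigenvalues vary smoothly with $d$. Raju and Sethna [5] later gave a formal treatment by normal forms.

These arguments assume that the renormalizations converge to a hyperbolic fixed point. A fixed point exists for every $d>1$ (Epstein [6], Martens [7]), and the limit of large degree was studied by Eckmann and Wittwer [8]. Hyperbolicity is known in the following cases:

- $d$ close to 1, by Collet, Eckmann and Lanford [9];
- even integer $d$, by Lanford [10] for $d=2$ and by the theory of Sullivan, McMullen and Lyubich [11, 12, 13];
- $d$ in an unspecified neighbourhood of each even integer, by Cruz and Smania [14] and Gorbovickis and Yampolsky [15].

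The results for non-integer $d$ are all perturbative. Smania [16] has recently proved monotonicity of entropy and density of hyperbolicity in (1) for every real $d>1$. I use his theorems below, but they do not give (2).

Here I prove convergence, hyperbolicity and the complete expansions on a whole half-line $d\ge d_0$. To my knowledge, even the leading laws (2) were not known on any unbounded interval of degrees.

## 2 Results

Write an even map as $f(x)=F(|x|^d)$ with $F(0)=1$. After rescaling $x$ by $\lambda$, the family (1) becomes $F^\lambda(y)=1-\lambda^{d-1}y$. With $s=s(F)=-F(1)$, the doubling operator $f\mapsto -s^{-1}f(f(sx))$ becomes

$$(TF)(y)=-s^{-1}F\big(F(s^dy)^d\big). \tag{3}$$

**Theorem.** *There is an absolute constant $d_0$ such that the following hold for every real $d\ge d_0$.*

1. *The sequence $T^nF^{\lambda_\infty}$ converges exponentially, on a complex neighbourhood of $[0,1]$, to a fixed point $G$ of $T$. The function $G$ depends analytically on $d$.*

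2. *On the bounded holomorphic functions with $F(0)=1$ on a suitable neighbourhood of $[0,1]$, the operator $T$ is analytic near $G$ and $DT(G)$ is compact. It has exactly one eigenvalue of modulus at least 1. This eigenvalue $\delta$ is simple, real and greater than 1. The family $F^\lambda$ crosses the stable manifold of $G$ transversally.*

3. *Put $\alpha=-1/s(G)$, and let $\mu_1,\mu_2,\dots$ be the other non-zero eigenvalues. Let $\Gamma$ be the set of finite products of $\delta^{-1},\mu_1,\mu_2,\dots$, including the empty product 1. There are polynomials $a_\gamma,b_\gamma$ such that, for every $\varepsilon\in(0,1)$,*

$$\lambda_\infty-\lambda_k=\delta^{-k}\Big(\sum_{\gamma\in\Gamma,\ |\gamma|\ge\varepsilon}a_\gamma(k)\gamma^k+O(\varepsilon^k)\Big), \tag{4}$$

$$\phi_k=\alpha^{-k}\Big(\sum_{\gamma\in\Gamma,\ |\gamma|\ge\varepsilon}b_\gamma(k)\gamma^k+O(\varepsilon^k)\Big). \tag{5}$$

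*The sums are finite, and $a_1,b_1$ are non-zero constants. The numbers $\alpha$ and $\delta$, and each eigenvalue while it is simple, are analytic functions of $d$.*

In the notation of [2], the scaling exponents are $\delta_i=\delta/\gamma$ and $\alpha_i=\alpha/\gamma$, with $\gamma$ ranging over the same set. The polynomial factors allow for multiple eigenvalues and for coincidences among their products.

The proof of part 3 applies to any analytic family that crosses the stable manifold transversally. Thus $\alpha$, $\delta$ and $\Gamma$ are the same for all analytic families near (1).

## 3 Theory

The pushforward of quadratic differentials by a polynomial does not increase their $L^1$ norm. This is the basis of Thurston's theorem [17] and of Tsujii's proof of transversality [18]. It depends on the sheets of $z^d$ closing up, which fails for non-integer $d$. Levin, Shen and van Strien [19] obtained transversality for large real $d$ by another method, with a bound on $d$ that depends on the combinatorics. I shall instead change the norm, so that the sheets far from the real axis can be replaced by their average.

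Constants $c,C>0$ and $0<\vartheta<1$ may change from line to line. In Section 3.2 they are absolute. Elsewhere they may depend on $d$, but not on the period or the level of renormalization.

### 3.1 Known facts

Call $F$ *admissible* if $F'<0$ on $[0,1]$ and $0<s<F(s^d)$. For $1\le k\le\infty$, let $f$ be the rescaled map with parameter $\lambda=\lambda_{k+1}$, and put $F_n=T^nF^\lambda$.

**(A) Uniqueness.** For every real $d>1$, Smania [16, Theorems 1.2 and 1.3] proved that hyperbolic parameters are dense, and that $\partial_\lambda f_\lambda^n(0)/(f_\lambda^{n-1})'(\lambda)>0$ whenever 0 has least period $n$. This inequality makes the kneading sequence monotone, with each periodic critical itinerary occurring once [18, 19].

Consequently $\lambda_{k+1}$ is the only parameter for which $F_0,\dots,F_{k-1}$ are admissible and $F_k(1)=0$. The $\lambda_k$ increase to $\lambda_\infty$, the only parameter for which every $F_n$ is admissible.

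**(B) Real bounds.** Put $x_j=f^j(0)$ and $c_n=x_{2^n}$. For $n\le k$ and $1\le i\le2^n$, let $I_{n,i}$ be the interval with endpoints $x_i,x_{i+2^n}$. It is the image of $[0,1]$ under

$$\Phi_{n,i}(y)=f^i(|c_n|y^{1/d}).$$

Let $\Omega(r)$ be the complex $r$-neighbourhood of $[0,1]$. The real a priori bounds, valid for every real $d>1$ (see [20, Chapter VI], [7] and [15]), give the following.

- For $n<k$, the interval $I_{n,i}$ consists of $I_{n+1,i}$, $I_{n+1,i+2^n}$ and a gap between them. All three have length at least $c|I_{n,i}|$.
- Each $\Phi_{n,i}$ extends univalently to a fixed neighbourhood $\Omega(c)$.

The second statement is the usual real Koebe space combined with Koebe's distortion theorem. The latter applies because $\Phi_{n,i}^{-1}$ is a composition of affine maps and $d$-th roots, and so is univalent on a slit plane.

Write $I_n=I_{n,2^n}$ for the interval containing 0. Put $J_n=I_{n+1,2^n}$ for $n<k$, and $J_k=\{c_k\}$. The non-zero orbit points in $I_n$ are those in the sets $J_m$, $m\ge n$. The bounds with $i=1$ show that $\xi_n=d\log|c_n|$ satisfies $c\le\xi_n-\xi_{n+1}\le C$. They also show that the images of the $J_n$ under $x\mapsto d\log|x|$ are at mutual distance at least $c$.

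**(C) Even degrees.** For even $d$ and $k=\infty$, the sequence $F_n$ converges uniformly on $[0,1]$ ([11, 12]; see also [15]).

I also need the following consequence of (B). Let $\mathcal B_r$ be the Banach space of bounded holomorphic functions on $\Omega(r)$ that are real on the real axis, with supremum norm $\|\cdot\|_r$.

**(D) Analyticity.** *If $r$ is small and $N$ is then sufficiently large, $T^N$ is analytic and bounded on a ball of fixed radius about $(F_n,d)$ in $\mathcal B_r\times\mathbb R$, with values in $\mathcal B_{2r}$. This holds for all $n\le k-N$.*

Indeed, up to a constant factor, $T^NF=F\circ\psi_{2^N-1}$, where $\psi_0$ is linear and $\psi_i=(\pm F\circ\psi_{i-1})^d$. For $F=F_n$ we have

$$F_n\circ\psi_i=c_n^{-1}\Phi_{n+N,(i+1)2^n}.$$

By (B) and Koebe's theorem, for small $r$ the functions raised to the power $d$ stay away from zero on $\Omega(2r)$. Also $\psi_i(\Omega(2r))$ lies within $C\vartheta^N$ of $[0,1]$, hence in $\Omega(r/2)$ for large $N$. Both properties persist under small perturbations. I fix such $r$ and $N$.

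### 3.2 A contracted norm

Let $k$ be finite, so that the critical orbit is periodic. A *charge* is a function

$$q(z)=\sum_j\frac{p_j}{z-x_j},\qquad p_j\in\mathbb R,\qquad \sum p_j=\sum p_jx_j=0,$$

where the sum runs over that orbit. For a function $v$ on the orbit put $\langle q,v\rangle=\sum p_jv(x_j)$. Define

$$f^*v(x)=\frac{v(f(x))-v(1)}{f'(x)}\quad(x\ne0),\qquad f^*v(0)=0.$$

The operator $f^*$ preserves affine functions. Hence $\langle Pq,v\rangle=\langle q,f^*v\rangle$ defines a linear operator $P$ on charges.

Call an area density on the upper half-plane $\mathbb H$ *regular* if the logarithm of its ratio to hyperbolic area is 4-Lipschitz in the hyperbolic metric. Sums of regular densities are regular. Let $\|q\|$ be the integral of the least regular majorant of $|q|$. This is a norm, and

$$\|q\|\le C\int_{\mathbb H}|q|\,dA. \tag{6}$$

To see (6), note that $C(\operatorname{Im}z)^{-2}\int e^{-4\operatorname{dist}(z,z')}|q(z')|\,dA(z')$ is regular and dominates $|q|$ by the mean value inequality. Its integral is a constant multiple of $\int|q|$.

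I use logarithmic coordinates $u=\xi+i\eta$. The strip $0<\eta<\pi D$ has hyperbolic metric $\rho_D|du|$, where $\rho_D=1/(D\sin(\eta/D))$. A density $\sigma$ on this strip is regular exactly when

$$|\nabla\log\sigma-2\nabla\log\rho_D|\le4\rho_D. \tag{7}$$

For $x_j\ne0$ put $e_j=p_jx_j$ and $u_j=d\log|x_j|$. The $u_j$ are distinct and $\sum e_j=0$. Define

$$Q_D(u)=\frac1D\sum_je_j\coth\frac{u-u_j}{D},\qquad Q=Q_d,\qquad L=\frac{\pi d}2.$$

The function $Q_D$ has period $i\pi D$, satisfies $Q_D(\bar u)=\overline{Q_D(u)}$, and tends to 0 as $|\xi|\to\infty$.

**Lemma 1.** *There is an absolute constant $d_0$ with the following property. If $d\ge d_0$ and $q\ne0$, there is a regular density $\sigma\ge|Q|$ on $0<\eta<2L$ such that*

$$\int_{L/2<\eta<L}\big(\sigma-|\operatorname{Re}Q|\big)\,dA\le8d\,\big(\|q\|-\|Pq\|\big). \tag{8}$$

*Proof.* We have $z^2q(z)=\sum e_jz/(z-x_j)$. In the coordinate $u=d\log z$, the even part of this function is $dQ/2$. Take the least regular majorant of $|q|$, average it with its reflection in the imaginary axis, transfer it to the coordinate $u$, and multiply by $2d$. This gives a regular $\sigma\ge|Q|$, symmetric about $\eta=L$, with

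$$\int_{0<\eta<L}\sigma\,dA=d\|q\|.$$

Similarly, in the coordinate $z=1-\lambda^{d-1}e^u$ we have $(z-1)^2Pq(z)=Q_2(u)/d$. Therefore any regular $\sigma'\ge|Q_2|$ on $0<\eta<\pi$ satisfies $d\|Pq\|\le\int\sigma'$. I construct such a $\sigma'$ in four steps.

*Step 1: averaging the distant sheets.* Extend $\sigma$ evenly to $|\eta|\le L$. Choose a smooth even function $0\le\chi(\eta)\le1$, equal to 1 for $|\eta|\le L/4$ and to 0 for $|\eta|\ge L/2$, with

$$|\chi^{(l)}|\le Cd^{-l}\quad(l\le3),\qquad |\chi'|+|\chi''|\le Cd^{-1}\sqrt{1-\chi}. \tag{9}$$

For example, let $1-\chi$ be the fourth power of a fixed smooth step function of $|\eta|/L$.

For $g$ supported in $|\eta|\le L$, put $\operatorname{Per}g(u)=\sum_{l\in\mathbb Z}g(u+2\pi il)$. The functions $Q_2$ and $\operatorname{Per}(\chi Q)$ have the same poles and residues. Their difference is smooth and bounded on the cylinder $\mathbb C/2\pi i\mathbb Z$. Write

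$$Q_2=\operatorname{Per}(\chi Q)+M(\xi)+E(u),$$

where $E$ has mean zero on each circle $\xi=\text{const}$.

The integral of $Q_D$ over a vertical period is $\pi\sum e_j\operatorname{sgn}(\xi-u_j)$, independently of $D$. Hence

$$M=\frac1{2\pi}\int_{-L}^{L}(1-\chi)Q\,d\eta,\qquad |M|\le S:=\frac1{2\pi}\int_{-L}^{L}(1-\chi)\sigma\,d\eta,$$

and $M$ is real.

On bounded functions with zero circular means, the Laplacian is inverted by convolution with the real kernel

$$K(u)=\frac1{4\pi}\log\big(1-2e^{-|\xi|}\cos\eta+e^{-2|\xi|}\big).$$

This kernel annihilates functions of $\xi$ alone. Away from the poles, $\Delta(\chi Q)=2\partial_\eta(\chi'Q)-\chi''Q$. Thus

$$E=K*\operatorname{Per}(\chi''Q)-2(\partial_\eta K)*\operatorname{Per}(\chi'Q). \tag{10}$$

The function $\kappa=|K|+|\partial_\eta K|$ satisfies $\int\kappa e^{|\xi|/2}\,dA<\infty$.

*Step 2: the error.* By (7), $|\nabla\log\sigma|\le C/d$ for $L/8\le\eta\le 15L/8$. There $\sigma$ is comparable with $S(\xi)/d$. Cauchy's estimate gives $|Q'|\le C\sigma/d$ on the support of $1-\chi$. Each periodization has at most $Cd$ terms. For large $d$, formulas (9) and (10) therefore give

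$$|S'|+|M'|+|E|+|\nabla E|\le CS/d. \tag{11}$$

The imaginary part of $E$ obeys a better estimate. Put

$$\Lambda=\int_{|\eta|<L}(1-\chi)\big(\sigma-|\operatorname{Re}Q|\big)\,dA.$$

The kernels in (10) are real, so $\operatorname{Im}E$ depends only on $\operatorname{Im}Q$. By (9) and the Cauchy–Schwarz inequality,

$$(\operatorname{Im}E)^2\le\frac{CS}{d^2}\;\kappa*\operatorname{Per}\Big((1-\chi)\frac{(\operatorname{Im}Q)^2}{\sigma}\Big).$$

Since $(\operatorname{Im}Q)^2\le2\sigma(\sigma-|\operatorname{Re}Q|)$, integration over the cylinder gives

$$\int\frac{(\operatorname{Im}E)^2}{S}\,dA\le\frac{C\Lambda}{d^2}. \tag{12}$$

*Step 3: the majorant.* Take $d$ so large that $|E|\le S/2$. Put

$$t=\frac MS,\qquad \widetilde S=S+t\operatorname{Re}E,\qquad \sigma_0=\frac12\Big(\frac{|M+E|^2}{\widetilde S}+\widetilde S\Big).$$

Then $\sigma_0\ge|M+E|$ and $\sigma_0\ge S/4$. By (11), $|\nabla\sigma_0|\le CS/d$.

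The identity $M+\operatorname{Re}E=t\widetilde S+(1-t^2)\operatorname{Re}E$ gives

$$\sigma_0=\frac{1+t^2}2\widetilde S+t(1-t^2)\operatorname{Re}E+\frac{(1-t^2)^2(\operatorname{Re}E)^2+(\operatorname{Im}E)^2}{2\widetilde S}.$$

Averaging over $\eta$ removes the terms linear in $E$, and leaves

$$\operatorname{mean}\sigma_0\le S-\tfrac14(1-t^2)S+\operatorname{mean}(\operatorname{Im}E)^2/S.$$

Moreover,

$$(1-t^2)S\ge S-|M|\ge\frac1{2\pi}\int_{-L}^L(1-\chi)\big(\sigma-|\operatorname{Re}Q|\big)\,d\eta.$$

With (12), this shows for large $d$ that the integral of $\sigma_0$ over the cylinder is at most $\int_{|\eta|<L}(1-\chi)\sigma-\Lambda/8$.

Set $\sigma'=\operatorname{Per}(\chi\sigma)+\sigma_0$. This function is even in $\eta$, dominates $|Q_2|$, and satisfies

$$\int_{0<\eta<\pi}\sigma'\,dA\le d\|q\|-\Lambda/16. \tag{13}$$

*Step 4: regularity.* Each sheet $\sigma(u+2\pi il)$ satisfies (7) with $D=1$, provided that

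$$4\rho_d(Y)+2\big|\cot Y-d^{-1}\cot(Y/d)\big|\le4/|\sin Y|\qquad(0<Y\le L). \tag{14}$$

For $Y<\pi$, use the expansions

$$\frac1Y-\cot Y=\sum_{l\ge1}\beta_lY^{2l-1},\qquad \frac1{\sin Y}-\frac1Y=\sum_{l\ge1}(1-2^{1-2l})\beta_lY^{2l-1},$$

where $\beta_l>0$. Subtracting the corresponding expansions in $Y/d$, divided by $d$, multiplies the $l$-th terms by $1-d^{-2l}$. Then (14) follows term by term from $1-2^{1-2l}\ge1/2$.

For $Y>\pi$ and $d\ge6$ we have $\rho_d(Y)\le1/3$. The left side of (14) is then at most $6\rho_d+2/|\sin Y|\le4/|\sin Y|$.

The terms involving $\chi'$ and $\nabla\sigma_0$ contribute at most $CS/d$ to $\nabla\sigma'$. Since $|\nabla\log\rho_1|\le\rho_1$, we obtain

$$|\nabla\sigma'-2\sigma'\nabla\log\rho_1|\le4\rho_1\operatorname{Per}(\chi\sigma)+2\rho_1\sigma_0+CS/d.$$

For large $d$ this is at most $4\rho_1\sigma'$, because $\rho_1\sigma_0\ge S/4$. Thus $\sigma'$ is regular, and (8) follows from (13). ∎

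### 3.3 The linearized problem

From now on $d\ge d_0$. For a charge $q\ne0$, with $\sigma$ as in Lemma 1, define

$$B_n=\sigma(\xi_n+iL),\qquad \Lambda_n=\int_{|\xi-\xi_n|<1,\ L-1<\eta<L}\big(\sigma-|\operatorname{Re}Q|\big)\,dA.$$

These rectangles have bounded overlap, so Lemma 1 gives

$$\sum_n\Lambda_n\le C\|q-Pq\|. \tag{15}$$

**Lemma 2.** *Let $w$ range over a bounded subset of $C^7(\mathbb R)$, with $w'=0$ outside a fixed interval. Put $\Sigma=\sum_je_jw(u_j-\xi_n)$. Then $|\Sigma|\le CB_n$. If also $w(-\infty)=1$ and $w(+\infty)=0$, then*

$$B_n\le C\big(|\Sigma|+\Lambda_n\big).$$

*Proof.* Translate so that $\xi_n=0$. Let $\chi_1(\eta)$ be a smooth cut-off, equal to 1 near 0 and supported in $|\eta|<1$. Put

$$\widehat w(u)=w(\xi)+\chi_1(\eta)\sum_{l=1}^6w^{(l)}(\xi)\frac{(i\eta)^l}{l!}.$$

Then $\bar\partial\widehat w=O(\eta^6)$, with support in a fixed range of $\xi$. In that range (7) gives $|Q|\le\sigma\le CB_n|\eta|^{-6}$. By Stokes' theorem on the cylinder of circumference $2L$,

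$$\Sigma=-\frac1\pi\int_{|\eta|<L}Q\,\bar\partial\widehat w\,dA. \tag{16}$$

This proves the first estimate.

Suppose the second fails. There is then a sequence of examples with $B_n=1$ along which $\Sigma$ and $\Lambda_n$ tend to 0. By (7) and Montel's theorem, a subsequence of $\sigma$ and $Q$ converges locally uniformly on $0<\eta<2L$.

In the limit $|Q|\le\sigma=|\operatorname{Re}Q|$ on a rectangle. So the limiting $Q$ is a real constant, and it equals $\pm1$ because $\sigma(iL)=1$. Dominated convergence in (16) gives $\Sigma\to\pm L/\pi$, a contradiction. ∎

Lemma 1 alone does not control regions where $Q$ is nearly constant. For these I use the dynamics. For $n<k$ define a function $v_n$ on the orbit by

$$v_n(f^i(x))=(f^i)'(x)\,x\qquad(x\in I_{n+1},\ 1\le i\le2^n),$$

and let $v_n=0$ at the other orbit points. On $I_{n+1,i}$ this says that $v_n(\Phi(y))=dy\,\Phi'(y)$, with $\Phi=\Phi_{n+1,i}$. Thus $|v_n|\le C|I_{n+1,i}|$ there. Since $v_n(1)=0$, direct substitution gives

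$$f^*v_n-v_n=x\,\mathbf 1_{I_{n+1}}-v_n\mathbf 1_{J_n}.$$

By (B), the right side has the form $x\,w(d\log|x|-\xi_n)$, with $w$ as in the second part of Lemma 2. Its pairing with $q$ is $\langle Pq-q,v_n\rangle$. Summing Lemma 2 over $n<k$, and using (15) and $B_k\le CB_{k-1}$, we obtain

$$\sum_{n\le k}B_n\le C\Big(\|q-Pq\|+\sum_{n<k}|\langle q-Pq,v_n\rangle|\Big). \tag{17}$$

As $B_n>0$ for $q\ne0$, the operator $1-P$ is invertible on the finite-dimensional space of charges.

**Proposition 3.** *Let $k$ be a multiple of $N$. Let $h_0,h_N,\dots,h_k\in\mathcal B_r$ vanish at 0, with $h_0$ linear and $h_k(1)=0$. Put*

$$\zeta_n=h_n-DT^N(F_{n-N})h_{n-N},\qquad Z=\max_{n\ge N}\|\zeta_n\|_r.$$

*Then $\max_n\|h_n\|_r\le CZ$, with $C$ independent of $k$.*

*Proof.* Put $\zeta_0=h_0$, and $\zeta_n=0$ when $N$ does not divide $n$. I first realize each $\zeta_n$ as a perturbation of $f$. Define

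$$w_n(y)=\frac{\zeta_n(y)}{dy\,F_n'(y)},\qquad X_n(x)=x\,w_n(|x/c_n|^d)\,\mathbf 1_{I_n}(x),\qquad X=\sum_nX_n.$$

The function $w_0$ is constant. For $n\ge1$, the function $w_n$ is holomorphic and bounded by $CZ$ on a fixed neighbourhood of $[0,1]$.

Replacing $f(x)$ by $f(x+\epsilon X_n(x))$ on $I_n$ changes $F_n$ by $\epsilon\zeta_n$, to first order. By induction, the terms $X_0,\dots,X_n$ together change $F_n$ by $\epsilon h_n$.

The resulting variation of the critical orbit is given by

$$v(x_0)=0,\qquad v(x_{j+1})=f'(x_j)\big(v(x_j)+X(x_j)\big).$$

The condition $h_k(1)=0$ says that $v(x_{2^{k+1}})=0$. Hence $v$ is a function on the periodic orbit, and $f^*v-v=X$.

The variation of $x/c_n$ is $V_n(x)=v(x)/c_n-xv(c_n)/c_n^2$. For an orbit point $x\in I_n$, the chain rule gives

$$V_n(f^{2^n}(x))=h_n(|x/c_n|^d)+(f^{2^n})'(x)\Big(V_n(x)+c_n^{-1}\sum_{m>n}X_m(x)\Big). \tag{18}$$

I claim that $|V_n(x)|\le CZ$. Write $V_n(x)=\langle q_0,v\rangle$, where $q_0$ is a charge with poles at $0,c_n,x$. After scaling by $c_n$, it is

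$$\frac{t(t-1)}{z(z-1)(z-t)},\qquad t=x/c_n\in[-1,1].$$

Its $L^1$ norm is bounded uniformly in $t$, so $\|q_0\|\le C$ by (6). For $m<n$ the function $v_m$ vanishes on $I_n$. For $m\ge n$, (B) gives $|\langle q_0,v_m\rangle|\le C\vartheta^{m-n}$.

Solve $q-Pq=q_0$. By (17), $\sum B_m\le C$. Also $V_n(x)=-\langle q,X\rangle$. The term $X_0$ is linear and contributes nothing. For $l\ge1$, with $y_j=|x_j/c_l|^d$,

$$\langle q,X_l\rangle=w_l(0)\sum_{x_j\in I_l}e_j+\sum_{m=l}^k\ \sum_{x_j\in J_m}e_j\big(w_l(y_j)-w_l(0)\big).$$

The first part of Lemma 2 bounds this by $CZ\sum_{m\ge l}e^{\xi_m-\xi_l}B_m$. Summing over $l$ proves the claim.

In (18) the derivative is bounded, and $\sum_{m>n}|X_m|\le CZ|c_n|$. Hence

$$|h_n(y_l)|\le CZ,\qquad y_l=|c_{n+l}/c_n|^d,\quad 0\le l\le k-n. \tag{19}$$

In particular $\|h_0\|_r\le CZ$.

It remains to pass from (19) to the norm. The ratios $y_{l+1}/y_l$ lie in a fixed compact subset of $(0,1)$. For every $\varepsilon>0$ there are therefore $l_0$ and $C_\varepsilon$ such that

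$$\|h\|_r\le\varepsilon\|h\|_{2r}+C_\varepsilon\max_{l\le l_0}|h(y_l)|\qquad(h\in\mathcal B_{2r}).$$

Otherwise Montel's theorem would produce a non-zero function vanishing on a sequence of distinct points tending to 0.

Apply this to $h_n-\zeta_n$, whose norm in $\mathcal B_{2r}$ is at most $C\|h_{n-N}\|_r$ by (D). For small $\varepsilon$ and $N\le n\le k-l_0$ we obtain

$$\|h_n\|_r\le\tfrac12\|h_{n-N}\|_r+CZ.$$

This bounds these terms by $CZ$. The boundedly many remaining terms are controlled by (D). ∎

### 3.4 Convergence and hyperbolicity

Consider the system

$$F_0=F^\lambda,\qquad F_n=T^NF_{n-N}\quad(n=N,2N,\dots), \tag{20}$$

with unknowns $\lambda,F_N,F_{2N},\dots$ and the supremum norm on sequences. For finite $k$, stop at $n=k$ and impose $F_k(1)=0$. Denote its linearization $h\mapsto\zeta$ by $\mathcal L_k$.

For finite $k$, solving forwards leaves one scalar equation for the slope of $h_0$. By Proposition 3 its coefficient is non-zero. Thus $\mathcal L_k$ is invertible and $\|\mathcal L_k^{-1}\|\le C$.

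**The infinite problem.** Given a bounded sequence $\zeta$, solve the finite problems and let $k\to\infty$ along a subsequence for which $h_0$ converges. The recursion shows that every $h_n$ converges. So $\mathcal L_\infty$ is onto.

Its kernel has dimension at most one, since a homogeneous solution is determined by $h_0$. If the kernel were non-zero, the implicit function theorem would give solutions of (20), uniformly near the given one, for an open interval of $\lambda$. By (B), all their renormalizations would be admissible. This contradicts (A), so $\mathcal L_\infty$ is invertible.

The operator $\mathcal L_\infty$ couples only consecutive terms. Conjugating it by a weight $\vartheta^n$, with $\vartheta$ close to 1, is therefore a small perturbation. Hence $\mathcal L_\infty$, and every operator obtained by a uniformly small change of its coefficients, is also invertible on sequences that are $O(\vartheta^n)$.

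**Continuation in the degree.** Fix $d_*\ge d_0$, with its $r$ and $N$, and take $k=\infty$. By the implicit function theorem and (A), the sequence $(F_n)_{N\mid n}$ depends analytically on $d$ near $d_*$, as a bounded sequence in $\mathcal B_r$. By (D) for $N+1$, so does $(F_{n+1})_{N\mid n}$. Put

$$\Delta_n=F_{n+1}-F_n,\qquad \omega(d)=\limsup_{n\to\infty,\ N\mid n}\|\Delta_n\|_r.$$

The function $\omega$ is continuous near $d_*$.

I claim that there is $\varepsilon>0$ such that, for $d$ near $d_*$, the inequality $\omega(d)<\varepsilon$ forces exponential convergence. For multiples $n$ of $N$ beyond some $n_0\ge N$,

$$\Delta_{n+N}=\Big(\int_0^1DT^N(F_n+t\Delta_n)\,dt\Big)\Delta_n.$$

These operators are uniformly close to the coefficients of $\mathcal L_\infty$ at $d_*$. Substitute them for those coefficients when $n\ge n_0$. The new operator is invertible both on bounded sequences and on sequences that are $O(\vartheta^n)$.

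It sends the bounded sequence $\Delta_n\mathbf 1_{n\ge n_0}$ to a finitely supported sequence. Therefore $\Delta_n=O(\vartheta^n)$ for multiples of $N$. Applying (D) to $T^l$, $N\le l<2N$, gives the same estimate for all $n$. This proves the claim.

Conversely, uniform convergence of $F_n$ on $[0,1]$ implies $\omega(d)=0$, because the sequence is bounded in $\mathcal B_{2r}$. So near $d_*$, convergence is equivalent both to $\omega=0$ and to $\omega<\varepsilon$.

The set of degrees for which $F_n$ converges is thus open and closed in $[d_0,\infty)$. By (C) it is not empty, so it is the whole half-line. The limit $G$ is a fixed point. It is analytic in $d$, because taking the limit is a bounded linear operation on convergent sequences. This proves part 1.

**The spectrum.** The operator $DT^N(G)$ is compact by (D). Suppose it had an eigenvalue $\mu$ with $|\mu|=1$ and eigenvector $h$. Multiply the sequence $\mu^{n/N}h$ by a slowly varying cut-off supported at large $n$. This gives sequences of norm one on which $\mathcal L_\infty$ is arbitrarily small, which is impossible. Hence $G$ is hyperbolic.

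For large $n$, the map $F_n$ lies on the local stable manifold. A vector at $F_n$ has a bounded forward orbit exactly when it is tangent to that manifold. Injectivity of $\mathcal L_\infty$ shows that $\partial_\lambda F_n$ is not tangent to it. Surjectivity, applied to a defect supported at time $n$, shows that $\partial_\lambda F_n$ and the tangent space together span the whole space. Thus the unstable dimension is one and the family is transversal.

**The superstable surface.** I next show that the unstable manifold crosses a surface $T^lF(1)=0$ transversally.

Choose local coordinates $(t,z)$ in which the unstable and stable manifolds are $z=0$ and $t=0$. Consider the parameters near $\lambda_\infty$ whose orbits remain in this chart until time $n$. By the inclination lemma, their maps $T^nF^\lambda$ form a graph $z=z_n(t)$ over a fixed interval $|t|\le t_0$, and $z_n\to0$ in $C^1$.

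Fix a large multiple $n$ of $N$. Then choose a multiple $k$ of $N$ so large that, at $\lambda_{k+1}$, the map $F_n$ lies on this graph with $|t|<t_0/2$. In the finite system (20), replace the equation at time $n$ by

$$F_n=\Pi(T^NF_{n-N}),\qquad \Pi(t,z)=(t,z-z_n(t)).$$

This change is $C^1$-small on a ball whose radius is independent of $n$ and $k$. Since $\|\mathcal L_k^{-1}\|\le C$, the new system has a nearby solution with invertible linearization.

In this solution $F_n$ lies on the unstable manifold and $T^{k-n}F_n(1)=0$, with admissible intermediate maps. Invertibility says that the derivative of $F\mapsto T^{k-n}F(1)$ along the unstable manifold is non-zero.

**From $T^N$ to $T$.** Put $\psi_0(y)=s^dy$ and $\psi_1(y)=G(s^dy)^d$, where $s=s(G)$. Compositions $\psi_w$ of length $N$ of these two maps are the maps appearing in (D). Enlarging $N$ if necessary, they satisfy $|\psi_w'|\le\vartheta^N$ on $[0,1]$. Both $\psi_0$ and $\psi_1$ therefore contract the metric with density

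$$\sum_{l<N}\vartheta^{-l}\max_{|w|=l}|\psi_w'(y)|$$

near $[0,1]$. They map a small neighbourhood $\Omega$ of $[0,1]$ in this metric compactly into itself.

By (3), $T$ is analytic and compact near $G$ on the bounded holomorphic functions on $\Omega$. High powers of $DT(G)$ extend such functions to $\Omega(r)$. So the non-zero eigenvalues of $DT^N(G)$ and their generalized eigenspaces are unchanged, as are the unstable manifold and the two transversality properties.

This proves part 2, apart from the sign of the real eigenvalue $\delta$, which is settled below. Analytic perturbation theory gives the assertions about dependence on $d$.

### 3.5 Parameter and orbital scaling

I now express $\lambda_k$ and $\phi_k$ through powers of compact operators. The construction follows Rugh's treatment of analytic hyperbolic maps [21].

Complexify the space, and choose analytic coordinates that straighten both invariant manifolds and linearize the unstable one. In them,

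$$T(t,z)=\Big(\delta t\big(1+O(\|z\|)\big),\ Bz+O\big((|t|+\|z\|)\|z\|\big)\Big).$$

Here $B$ is compact, with non-zero eigenvalues $\mu_j$, and $\|B\|<1$ in an equivalent norm.

Fix a small $\rho>0$. Pulling back the superstable surface, and taking $\rho'$ small, we may write it as a graph $t=b(z)$ over $\|z\|<\rho'$, with $b(0)\ne0$ and $|b|<\rho/2$.

After a fixed number of doublings, the family contains a graph $\mathcal C_0$ over $|t|<2\rho$, lying in $\|z\|<\rho'$. On it $\lambda=\lambda(t)$, with $\lambda(0)=\lambda_\infty$ and $\lambda'(0)\ne0$. The successive graph transforms $\mathcal C_n$ converge exponentially to $z=0$.

Each $\mathcal C_n$ meets the superstable surface once. By (A), the corresponding parameter is $\lambda_k$, where $k-n$ is a fixed integer. Along the graphs, the derivative of the $t$-coordinate at step $j$ is $\delta(1+O(\vartheta^j))$. It follows that

$$|\lambda_\infty-\lambda_k|\asymp|\delta|^{-k}. \tag{21}$$

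Let $\mathcal H$ be the space of bounded holomorphic functions $\Psi(t,z)$ on $|t|>\rho$, $\|z\|<\rho'$ that vanish at $t=\infty$. Fix $\rho/|\delta|<\rho_*<\rho$, decreasing $\rho'$ if necessary. For a holomorphic weight $W$ with $W(0,0)=1$, put

$$(\mathcal M_W\Psi)(t,z)=\frac1{2\pi i}\oint_{|w|=\rho_*}\frac{W(w,z)\,\Psi(T(w,z))}{t-w}\,dw.$$

This is the part of $W\cdot\Psi\circ T$ with negative powers of $t$. The function $\Psi$ is evaluated only on a relatively compact subset of its domain. By equicontinuity, $\mathcal M_W$ is compact.

**Lemma 4.** *Every non-zero eigenvalue of $\mathcal M_W$ lies in $\delta^{-1}\Gamma$.*

*Proof.* Let $\mathcal M_W\Psi=\nu\Psi$ with $\nu\ne0$. Write the lowest non-zero homogeneous part of $\Psi$ in $z$, of degree $m$ say, as $\sum_{j\ge1}t^{-j}p_j(z)$. Then $\|p_j\|\le C\rho^j$.

Let $B(t)$ be the $z$-derivative of the second component of $T$ at $(t,0)$. Expand

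$$W(t,0)\,p(B(t)z)=\sum_{i\ge0}t^i(K_ip)(z).$$

Then $\|K_i\|\le C(2\rho)^{-i}$ and $K_0p=p\circ B$. Comparing coefficients gives

$$\nu p_j=\sum_{i\ge0}\delta^{-j-i}K_ip_{j+i}.$$

Hence $A_j=\sup_{l\ge j}\rho^{-l}\|p_l\|$ satisfies $|\nu|A_j\le C|\delta|^{-j}A_j$. Thus $p_j=0$ for large $j$. For the last non-zero $p_j$ we have

$$p_j\circ B=\nu\delta^jp_j.$$

Split off a finite-dimensional spectral subspace of $B$, so that the spectral radius on its complement is less than $|\nu\delta^j|$. Iterating the last equation shows that the multilinear form of $p_j$ vanishes whenever one argument lies in the complement. On the finite-dimensional part, the eigenvalues of $p\mapsto p\circ B$ are products of $m$ eigenvalues of $B$. So $\nu\in\delta^{-1}\Gamma$. ∎

For $a$ holomorphic on $|t|<2\rho$, define a bounded functional on $\mathcal H$ by

$$\ell_a(\Psi)=\frac1{2\pi i}\oint_{\mathcal C_0,\ |t|=3\rho/2}a\,\Psi\,dt.$$

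The non-negative powers of $t$ discarded by $\mathcal M_W$ form a function holomorphic in the whole disc, and integrate to zero along a graph. Changing variables one step at a time gives

$$\ell_a(\mathcal M_W^n\Psi)=\frac1{2\pi i}\oint a\,\Big(\prod_{j<n}W\circ T^j\Big)\,\Psi\circ T^n\,dt. \tag{22}$$

The contour in (22) is the preimage in $\mathcal C_0$ of the circle $|t|=3\rho/2$ in $\mathcal C_n$. By Lemma 4 and the spectral decomposition of a compact operator, each sequence (22) has an expansion to all orders in polynomial multiples of $(\gamma/\delta)^n$, $\gamma\in\Gamma$.

**Parameter scaling.** Take $W=1$, $a=\lambda'(t)$ and $\Psi=\log(1-b(z)/t)$. Inside the contour, $(1-b(z)/t)\circ T^n$ has one zero, at $\lambda_k$, and one pole, at $\lambda_\infty$. Integration by parts gives

$$\ell_{\lambda'}(\mathcal M_1^n\Psi)=\lambda_\infty-\lambda_k.$$

This proves (4). All elements of $\Gamma$ other than 1 have modulus less than 1, so (21) forces $a_1$ to be a non-zero constant. Since $\lambda_k<\lambda_\infty$ for every $k$, we also get $\delta>1$.

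**Orbital scaling.** At the parameter $\lambda_k$,

$$\phi_k=\lambda_k\prod_{j=0}^{k-2}\big(-s(F_j)\big).$$

Take $W(F)=s(F)/s(G)$, so that $-s(F)=\alpha^{-1}W(F)$. The factor $\lambda_k$ and the steps before $\mathcal C_0$ contribute a non-vanishing holomorphic function $a(t)$. The fixed number of final steps contribute a non-vanishing holomorphic function $p(z)$ on the superstable surface. The residue theorem in (22) gives

$$\alpha^n\phi_k=\frac{\ell_a\big(\mathcal M_W^n[\,p/(t-b)\,]\big)}{\ell_1\big(\mathcal M_1^n[\,1/(t-b)\,]\big)}, \tag{23}$$

because the same Jacobian appears in both residues.

That Jacobian has size $\delta^{-n}$, as in (21). Along the orbit, $W=1+O(\delta^{j-n}+\vartheta^j)$ at step $j$, so the product of the weights is bounded above and below. The numerator and denominator of (23) therefore both begin with a non-zero constant times $\delta^{-n}$. Since $\Gamma$ is closed under multiplication, dividing their expansions gives (5). This completes the proof of the theorem. ∎

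## 4 Conclusion

For every sufficiently large real degree, both period-doubling laws hold for $\lambda-|x|^d$. Their corrections, to all orders, are governed by one set of products of eigenvalues of the linearized doubling operator. This proves the picture proposed in [2] on a half-line of degrees, and extends hyperbolicity from neighbourhoods of the even integers to that half-line.

Section 3.5 needs only hyperbolicity and the two transversality properties. These are known for $d=2$ [13] and persist for nearby $d$, so (4) and (5) hold there as well.

The theorem does not settle all degrees. I have not evaluated $d_0$, and no claim is made for general $d<d_0$. The size of $d$ enters only through Lemma 1, and the same inequality on any interval containing an even integer would give the theorem on that interval. I have also not shown that every infinitely renormalizable map of degree $d$ converges to $G$, or determined which amplitudes in (4) and (5) vanish.
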